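\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\tr}{\operatorname{tr}}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title{The $L^4$ norm of eigenfunctions on the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cooke-Zygmund inequality
$$\|u\|_{L^4(\T^3)} \lesssim \|u\|_{L^2(\T^3)}$$
holds in dimension three, with an absolute constant, for all solutions of $-\Delta u = nu$, provided that $n$ avoids a set with $O(X^{1-\delta})$ elements up to $X$. For every eigenvalue we prove the inequality with a loss of $(\log n)^{1/4}$, in place of the known $n^{\eps}$, and with no loss if the frequencies of $u$ lie in a cap of angular radius $n^{-\eps}$. The proofs rest on a weighted inequality obtained by using Foschi's geometric identity at every prime. We do not decide whether the exceptional set can be removed.
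\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda\subset\R^3$ be an {\it integral lattice}, that is, a lattice of rank three with $x\cdot y\in\Z$ for all $x,y\in\Lambda$. We write $\Lambda^*$ for its dual and $d_\Lambda=[\Lambda^*:\Lambda]$ for the square of its covolume. We equip the torus $\T_\Lambda=\R^3/2\pi\Lambda^*$ with its normalized Lebesgue measure. The standard torus $\T^3$ corresponds to $\Lambda=\Z^3$. For an integer $n\geq1$, the solutions of $-\Delta u=nu$ on $\T_\Lambda$ are the sums
\begin{equation}\label{eigenfunction}
u(\xi)=\sum_{x\in\E_n}g(x)\,e^{ix\cdot\xi},\qquad\text{where}\qquad \E_n:=\{x\in\Lambda;\ |x|^2=n\}.
\end{equation}
This note is about the discrete adjoint restriction inequality
\begin{equation}\label{CZ}
\|u\|_{L^4}\lesssim\|u\|_{L^2},
\end{equation}
with a constant independent of the eigenvalue. In dimension two, \eqref{CZ} is a theorem of Cooke \cite{Co} and Zygmund \cite{Z}. Bourgain \cite{B} conjectured that the eigenfunctions of $\T^d$ are uniformly bounded in $L^p$ for $p<2d/(d-2)$, a range which includes \eqref{CZ} when $d=3$. See \cite[Section 2.2]{BGSZ} for this conjecture and some of its consequences.

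\medskip

In dimension three, the pairs of frequencies with a given nonzero sum lie on a circle. Counting the lattice points on that circle gives \eqref{CZ} with a loss of $\exp(O(\log n/\log\log n))$, an observation that goes back to Bourgain, and decoupling \cite{BD} gives a loss of $n^\eps$. Recently Jing and Wu \cite{JW} proved that any $N$ points on a sphere in $\R^3$ have additive energy $O_\eps(N^{2+\eps})$. Optimizing their recursion turns $N^\eps$ into $\exp(O(\sqrt{\log N}))$, and we know of no smaller loss in the literature. Put
$$K(\Lambda,n):=\sup_{u\neq0}\frac{\|u\|_{L^4(\T_\Lambda)}^4}{\|u\|_{L^2(\T_\Lambda)}^4},$$
where $u$ runs over the functions \eqref{eigenfunction}, and $K(\Lambda,n):=0$ if $\E_n$ is empty. Our main result reads as follows.

\begin{theorem}\label{Thm1}
There are an absolute constant $K_0$ and, for each $\eta>0$, a constant $K_\eta$ such that every integral lattice $\Lambda\subset\R^3$ has the following properties.
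\begin{itemize}
\item[(a)] $K(\Lambda,n)\leq K_0\log(4n)$ for all $n\geq1$.
\item[(b)] $K(\Lambda,n)\leq K_0$ for all but $O_\Lambda(X^{1-\delta})$ integers $n\leq X$, where $\delta=10^{-4}$.
\item[(c)] $K(\Lambda,n)\leq K_\eta$ for all but $O_{\Lambda,\eta}(X^{3/4+\eta})$ squarefree integers $n\leq X$.
\end{itemize}
\end{theorem}

The eigenvalues of $\T^3$ have density $5/6$ in the integers. Hence part (b) proves Bourgain's conjecture for $d=3$ and $p\leq4$ on almost every eigenspace, with no condition on the coefficients $g$. We have not been able to remove the exceptional set, so \eqref{CZ} for {\it every} eigenvalue remains open. On a flat torus that is not homothetic to any $\T_\Lambda$, inequality \eqref{CZ} is elementary (see Section \ref{irrational}). Thus the logarithmic bound of part (a) holds on every flat three-dimensional torus, with a constant depending on the torus.

\medskip

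The method comes from sharp restriction theory. If four points of a sphere of radius $\sqrt n$ centered at the origin add up to zero, then
\begin{equation}\label{Foschi}
|x_1+x_2|^2+|x_1+x_3|^2+|x_1+x_4|^2=4n.
\end{equation}
Foschi \cite{F} used this identity to find the sharp $L^2\to L^4$ extension inequality on $\mathbb S^2$, and Carneiro and Oliveira e Silva \cite[Section 5]{CO} carried the argument to higher dimensions. They apply the Cauchy-Schwarz inequality on the fibers of $(x_1,x_2)\mapsto x_1+x_2$ only after inserting a weight, and use \eqref{Foschi} to share the quadrilinear form among the three pairings of the four points. We do this at each prime $p$, with a positive definite kernel on the fibers that is built from the tree of $PGL_2$ over a $p$-adic field. After averaging over the three pairings, the kernel is bounded above by the $p$-adic valuation of a rational number that does not depend on $p$. Summing over $p$ produces the logarithm of that number, and \eqref{Foschi} bounds this logarithm from above.

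\medskip

The outcome is a weighted inequality. Let $v_p$ be the $p$-adic valuation and $t_+=\max\{0,t\}$. The {\it content} $\ct(a)$ of a nonzero $a\in\Lambda$ is the largest integer $j$ with $a\in j\Lambda$. Given $\Lambda$ and $n$, call a prime $p$ {\it simple} if $v_p(n)=1$ and $p\nmid 2d_\Lambda$. On the set $\A_n:=\{a\in\Lambda;\ 0<|a|^2<4n\}$ define the nonnegative weight
\begin{equation}\label{Omega}
\Omega(a):=\log\frac{4n}{|a|^2}+\sum_{p\ \mathrm{simple}}v_p\big(|a|^2\big)\log p+2\sum_{p\ \mathrm{not\ simple}}\big(v_p(\ct(a))-v_p(4n)\big)_+\log p.
\end{equation}
Let $\Sigma$ be the set of $(x_1,x_2,x_3,x_4)\in\E_n^4$ with $x_1+x_2+x_3+x_4=0$ and $x_i+x_j\neq0$ for all $i\neq j$.

\begin{theorem}\label{Thm2}
If $f:\E_n\to[0,\infty)$ is even, then
\begin{equation}\label{weighted}
\sum_{(x_1,x_2,x_3,x_4)\in\Sigma}\big(\Omega(x_1+x_2)-9\big)\,f(x_1)f(x_2)f(x_3)f(x_4)\leq12\log(4n)\,\|f\|_{\ell^2}^4.
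\end{equation}
\end{theorem}

The first term of \eqref{Omega} is large when the frequencies are close to one another. This gives a bound without exceptional eigenvalues.

\begin{corollary}\label{Cor3}
Let $0<\theta\leq1/2$. If $g$ is supported in a spherical cap of angular radius $\theta$, then the function \eqref{eigenfunction} satisfies
$$\|u\|_{L^4}^4\lesssim\left(1+\frac{\log(4n)}{\log(1/\theta)}\right)\|u\|_{L^2}^4,$$
with an absolute implied constant. In particular, \eqref{CZ} holds with a constant depending only on $\eps$ when $\theta\leq n^{-\eps}$.
\end{corollary}

For parts (b) and (c) of Theorem \ref{Thm1} we must also handle the circles on which $\Omega$ is small. Given $a\in\A_n$, write
\begin{equation}\label{defD}
m=4n-|a|^2,\qquad A_0=\frac{|a|^2}{\ct(a)^2},\qquad D(a)=\frac{A_0}{\gcd(A_0,\,d_\Lambda m^2)}.
\end{equation}
We say that $a$ is {\it $\eps$-thin} if $D(a)\geq(4n)^{1-\eps}$. For most $n$, the circle attached to a thin vector has a bounded number of lattice points.

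\begin{theorem}\label{Thm4}
Let $k\geq3$ be an integer and $\eps=k^{-2}$. There is $M=M(k)$ such that, for all but $O_k(X^{3/4+6/k})$ integers $n\leq X$, every $\eps$-thin $a\in\A_n$ has at most $M$ representations $a=x_1+x_2$ with $x_1,x_2\in\E_n$.
\end{theorem}

The positivity behind Theorems \ref{Thm2} and \ref{Thm4} has its origin in the argument of Cilleruelo and C\'ordoba \cite{CC} for lattice points on short arcs of a circle. For $\Lambda=\Z^3$, the set $\Sigma$ was studied by Benatar and Maffucci \cite{BM}, whose estimate $\#\Sigma\leq(\#\E_n)^{7/4+o(1)}$ (for $n\not\equiv 0,4,7 \bmod 8$) settles the case of coefficients of constant modulus. Density-one results for lattice points on circles are due to Bombieri and Bourgain \cite{BB}. Bounds without loss have lately been obtained by Xie and Zhang \cite{XZ} for $d=2$ and $4<p<6$, and by Pezzi \cite{P} for $d\geq5$ and $p>2d/(d-4)$. For the lattice points on the paraboloid in $\R^3$, the analogue of Theorem \ref{Thm1} (a) was proved by Herr and Kwak \cite{HK} by means of the Szemer\'edi-Trotter theorem. There the logarithm is necessary, in contrast with part (b) and Corollary \ref{Cor3}.


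\section{Proof of Theorem \ref{Thm2}}

\subsection{Preliminaries}\label{prelim}
Let $f\geq0$ be even, with $\|f\|_{\ell^2}=1$. For a function $\varphi$ on $\Sigma$ we write
$$Q[\varphi]:=\sum_{(x_1,x_2,x_3,x_4)\in\Sigma}\varphi(x_1,x_2,x_3,x_4)\,f(x_1)f(x_2)f(x_3)f(x_4).$$
To a point of $\Sigma$ we attach the nonzero lattice vectors and the positive integers
$$a=x_1+x_2,\quad b=x_1+x_3,\quad c=x_1+x_4,\qquad A=|a|^2,\quad B=|b|^2,\quad C=|c|^2.$$
Permuting $x_2,x_3,x_4$ permutes $a,b,c$. Therefore {\it $Q[\varphi]$ does not change if $a,b,c$ are permuted in the expression of $\varphi$}. We refer to this as the symmetry of $Q$.

\begin{lemma}[cf. {\cite[Lemma 4.2]{F}}, {\cite[Section 5.3]{CO}}]\label{Lem5}
The vectors $a,b,c$ are pairwise orthogonal, $A+B+C=4n$, and $ABC/d_\Lambda$ is the square of an integer.
\end{lemma}

\begin{proof}
The vectors $a+b+c$, $a-b-c$, $b-a-c$ and $c-a-b$ are $2x_1$, $2x_2$, $2x_3$ and $2x_4$. Comparing their lengths gives $a\cdot(b+c)=b\cdot(a+c)=c\cdot(a+b)=0$, and the first two claims follow. The product $ABC$ is then the square of the covolume of the sublattice spanned by $a,b,c$.
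\end{proof}

For $a\in\A_n$ put
$$W_a:=\Big\{w;\ \tfrac12(a+w)\in\E_n \text{ and } \tfrac12(a-w)\in\E_n\Big\},\qquad F_a(w):=f\big(\tfrac12(a+w)\big)\,f\big(\tfrac12(a-w)\big).$$
Every $w\in W_a$ lies in $\Lambda$, is orthogonal to $a$, and has $|w|^2=m=4n-|a|^2$. The set $W_a$ is symmetric, the function $F_a$ is even, and
\begin{equation}\label{Fa}
\sum_{a\in\A_n}\|F_a\|_{\ell^2}^2\leq1.
\end{equation}
The points of $\Sigma$ with $x_1+x_2=a$ correspond bijectively, through $w=x_1-x_2$ and $w'=x_3-x_4$, to the pairs $w,w'\in W_a$ with $w'\neq\pm w$. In these coordinates
\begin{equation}\label{coordinates}
w=b+c,\qquad w'=b-c,\qquad m=B+C,\qquad f(x_1)f(x_2)f(x_3)f(x_4)=F_a(w)F_a(w').
\end{equation}

\subsection{The local inequalities}
We shall estimate the average size of the rational number $4A/(B+C)$ at each place. Set
$$\Phi:=\frac{ABC}{(A+B)(B+C)(C+A)}.$$
If $h$ is the logarithm or one of the valuations $v_p$, the symmetry of $Q$ gives
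\begin{equation}\label{symmetrize}
Q\Big[h\Big(\frac{4A}{B+C}\Big)\Big]=h(4)\,Q[1]+\frac13\,Q[h(\Phi)].
\end{equation}
At the simple primes there is a pointwise bound.

\begin{lemma}\label{Lem6}
If $p$ is simple, then $v_p(\Phi)\geq\frac12v_p(A)$ on $\Sigma$.
\end{lemma}

\begin{proof}
Since $\Phi$ is symmetric, we may assume that $v_p(A)\geq v_p(B)\geq v_p(C)$. By Lemma \ref{Lem5}, $v_p(A+B+C)=1$ and $v_p(ABC)$ is even. In particular $v_p(C)\leq1$.

If $v_p(A)=0$, then $A,B,C$ and $4n-A$, $4n-B$, $4n-C$ are prime to $p$, and $v_p(\Phi)=0$. Suppose that $v_p(A)>0$. If $v_p(C)=0$, then $v_p(B)=0$ and $v_p(A)$ is even. If $v_p(C)=1$, then $v_p(A)+v_p(B)$ is odd. In both cases $v_p(A)\geq2$ and $v_p(A)>v_p(B)$. Hence $v_p(A+B)=v_p(B)$, $v_p(A+C)=v_p(C)$ and $v_p(B+C)=v_p(4n-A)=1$. This gives $v_p(\Phi)=v_p(A)-1\geq\frac12v_p(A)$.
\end{proof}

At the other primes the valuation of $\Phi$ may be negative. The next lemma controls it on average.

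\begin{lemma}\label{Lem7}
For every prime $p$ we have
$$Q\Big[v_p\Big(\frac{4A}{B+C}\Big)\Big]\geq Q\Big[\big(v_p(\ct(a))-v_p(4n)\big)_+\Big]-2\sum_{a\in\A_n}v_p\big(4n-|a|^2\big)\,\|F_a\|_{\ell^2}^2.$$
\end{lemma}

We first show how the two lemmas imply the theorem.

\begin{proof}[Proof of Theorem \ref{Thm2}]
Use \eqref{symmetrize} and Lemma \ref{Lem6} at the simple primes, and Lemma \ref{Lem7} at the others. Multiply by $\log p$ and add. Since $\sum_pv_p(r)\log p=\log r$ for every positive rational $r$, we obtain from \eqref{Omega} and \eqref{Fa} that
$$Q\Big[\log\frac{4A}{B+C}\Big]\geq\frac16\,Q\Big[\Omega(a)-\log\frac{4n}{A}\Big]-2\log(4n).$$
On the other hand, Lemma \ref{Lem5} gives
$$\frac1\Phi=(A+B+C)\Big(\frac1A+\frac1B+\frac1C\Big)-1\geq\frac{4n}{A}\geq 1.$$
By \eqref{symmetrize} it follows that
$$Q\Big[\log\frac{4A}{B+C}\Big]\leq(\log4)\,Q[1]-\frac13\,Q\Big[\log\frac{4n}{A}\Big].$$
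Comparing the two estimates, we find $Q[\Omega(a)]\leq(6\log4)\,Q[1]+12\log(4n)$. As $6\log4<9$, this is \eqref{weighted}.
\end{proof}

\subsection{Positivity on the tree - Proof of Lemma \ref{Lem7}}
Fix a prime $p$. The argument is the same for all primes, including those that divide $2nd_\Lambda$.

\medskip

\noindent{\it Step 1. Lattice vectors as matrices.} Let $e_1,e_2,e_3$ be an orthogonal basis of the rational span of $\Lambda$. Let $\K$ be a finite extension of $\Q_p$ that contains a square root of $-1$ and a square root $r_j$ of each $|e_j|^2$. Denote by $\OO$ its ring of integers and by $v$ the extension of $v_p$ to $\K$. Sending $e_j$ to $r_j$ times the $j$-th Pauli matrix defines a $\Q$-linear map $x\mapsto\hat x$ into the traceless $2\times2$ matrices over $\K$, with
\begin{equation}\label{clifford}
\hat x\hat y+\hat y\hat x=2(x\cdot y)I,\qquad\det\hat x=-|x|^2.
\end{equation}
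Let $y_1,y_2,y_3$ be a basis of $\Lambda$. By \eqref{clifford}, the $\OO$-span of the eight products $\hat y_1^{i_1}\hat y_2^{i_2}\hat y_3^{i_3}$, with $i_1,i_2,i_3\in\{0,1\}$, is a ring $\mathcal R$. The module $\mathcal R\,\OO^2$ is an $\OO$-lattice in $\K^2$ that is stable under $\mathcal R$. After a change of basis of $\K^2$ we may thus assume that {\it $\hat x$ has entries in $\OO$ for all $x\in\Lambda$}.

For a nonzero matrix $Z$, let $v(Z)$ be the least valuation of its entries. Then $v(ZZ')\geq v(Z)+v(Z')$, and $v(\hat x)\geq v(\ct(x))\geq0$ for nonzero $x\in\Lambda$.

\medskip

\noindent{\it Step 2. A length function on rotations.} For $Z\in GL_2(\K)$ put
$$\ell(Z):=v(\det Z)-2v(Z).$$
This does not change if $Z$ is multiplied by a nonzero scalar. We use the following classical fact \cite[Chapter II, \S1.1]{S}: the homothety classes of $\OO$-lattices in $\K^2$ are the vertices of a tree and, if each edge is given length equal to the valuation of a uniformizer, the distance between the classes of $Z\OO^2$ and $Z'\OO^2$ is $\ell(Z'^{-1}Z)$. The distance in a tree is the square of a Hilbert space distance (cf. \cite{H}). Indeed, send each vertex to the indicator function of the set of edges joining it to a fixed root, and weight the edges by their length.

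For nonzero $y\in\Lambda$ let $H_y$ be the rotation of $\R^3$ by the angle $\pi$ about $y$, and let $\Gamma$ be the group generated by these half-turns. By \eqref{clifford} we have $\hat y\hat x\hat y^{-1}=\widehat{H_yx}$. A matrix that commutes with every $\hat x$ is scalar. Hence $\gamma=H_{z_1}\cdots H_{z_r}\in\Gamma$ determines $\hat z_1\cdots\hat z_r$ up to a scalar, and we may define $\ell(\gamma):=\ell(\hat z_1\cdots\hat z_r)$. By the previous paragraph there is a map $\beta$ from $\Gamma$ to a real Hilbert space such that
\begin{equation}\label{hilbert}
\|\beta(\gamma)-\beta(\gamma')\|^2=\ell(\gamma'^{-1}\gamma)\qquad(\gamma,\gamma'\in\Gamma).
\end{equation}

\medskip

\noindent{\it Step 3. A positive definite kernel on each circle.} Fix $a\in\A_n$ with $W_a$ nonempty, and fix $w_0\in W_a$. For $w\in W_a$ let $\gamma_w$ be the rotation about $a$ that takes $w$ to $w_0$. It belongs to $\Gamma$, since it equals $H_{w+w_0}H_w$ if $w\neq-w_0$, and $H_a$ otherwise. Define
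$$V_w:=\beta(\gamma_w)-\beta(\gamma_wH_w).$$
By \eqref{hilbert}, $\|V_w\|^2=\ell(\hat w)\leq v(m)$.

Now let $w'\neq\pm w$, and let $b,c$ be as in \eqref{coordinates}. A rotation is determined by the images of $a$ and $w$. The one that takes $(a,w)$ to $(-a,w')$ is $H_b$, and the one that takes $(a,w)$ to $(a,w')$ is $H_bH_w$. Thus $\gamma:=\gamma_{w'}^{-1}\gamma_w$ satisfies
$$\gamma H_w=H_{w'}\gamma=H_b\qquad\text{and}\qquad\gamma=H_{w'}\gamma H_w=H_bH_w.$$
Polarizing \eqref{hilbert} we get
\begin{equation}\label{psi}
\langle V_w,V_{w'}\rangle=\tfrac12\big(\ell(\gamma H_w)+\ell(H_{w'}\gamma)-\ell(\gamma)-\ell(H_{w'}\gamma H_w)\big)=\ell(\hat b)-\ell(\hat b\hat w)=:\psi.
\end{equation}
We regard $\psi$ as a function on $\Sigma$. Expand the inequality $\|\sum_wF_a(w)V_w\|^2\geq0$. The terms with $w'=\pm w$ contribute at most $2v(m)\|F_a\|_{\ell^2}^2$. Summing over $a$ we arrive at
\begin{equation}\label{positivity}
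Q[\psi]\geq-2\sum_{a\in\A_n}v\big(4n-|a|^2\big)\,\|F_a\|_{\ell^2}^2.
\end{equation}

\medskip

\noindent{\it Step 4. Averaging over the three pairings.} The matrices $\hat a,\hat b,\hat c$ form a basis of the traceless matrices, and this basis is orthogonal for the form $\tr(ZZ')$. The matrix $\hat b\hat c$ is traceless and orthogonal to $\hat b$ and $\hat c$, so $\hat b\hat c=\kappa\hat a$ for a scalar $\kappa$. Squaring gives $\kappa^2A=-BC$, whence
\begin{equation}\label{vbc}
2v(\hat b\hat c)=v(BC/A)+2v(\hat a).
\end{equation}
Define $\tau:=v(2\hat b\hat c)-v(\hat b\hat w)$. From \eqref{psi} and \eqref{vbc},
$$\psi=2v(\hat b\hat w)-2v(\hat b)-v(B+C)=v\Big(\frac{4BC}{A(B+C)}\Big)+2v(\hat a)-2v(\hat b)-2\tau.$$
The symmetry of $Q$ gives $Q[v(\hat a)]=Q[v(\hat b)]$ and $Q[v(BC/A)]=Q[v(A)]$. Therefore
\begin{equation}\label{averaged}
Q\Big[v\Big(\frac{4A}{B+C}\Big)\Big]=Q[\psi]+2\,Q[\tau].
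\end{equation}

It remains to bound $\tau$ from below. Since $\hat b\hat w=BI+\hat b\hat c$, we have $2B=\tr(\hat b\hat w)$ and $2\hat b\hat c=2\hat b\hat w-\tr(\hat b\hat w)I$. Hence $v(\hat b\hat w)\leq\min\{v(2B),\,v(2\hat b\hat c)\}$, and so
$$\tau\geq\big(v(\hat b\hat c)-v(B)\big)_+\geq\big(v(\ct(c))-v(B)\big)_+.$$
Exchanging the roles of $a$ and $b$ in one of two copies of $Q[\tau]$, we deduce that
$$2\,Q[\tau]\geq Q\Big[\big(v(\ct(c))-v(A)\big)_++\big(v(\ct(c))-v(B)\big)_+\Big].$$
The expression in brackets is at least $(v(\ct(c))-v(4n))_+$. This is clear if $v(A)\leq v(4n)$ or $v(B)\leq v(4n)$. Otherwise the identity $A+B+C=4n$ forces $v(\ct(c))\leq v(C)=v(4n)$, and there is nothing to prove. By symmetry we may now replace $c$ with $a$. Together with \eqref{positivity} and \eqref{averaged}, this proves Lemma \ref{Lem7}. \qed


\section{Proof of Theorem \ref{Thm4} - counting thin circles}

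It suffices to show that there are $O_k(Y^{3/4+6/k})$ exceptional $n$ with $Y/2<4n\leq Y$. Implied constants in this section depend only on $k$. Let $M$ be twice the Ramsey number $\mathrm R(k,k^2+1)$. Suppose that $a\in\A_n$ is $\eps$-thin and that $\#W_a>M$. We use the notation \eqref{defD} and write $D=D(a)$. Then
\begin{equation}\label{sizes}
m\leq Y,\qquad D\geq\tfrac12Y^{1-\eps},\qquad|a|^2/D\leq2Y^\eps,
\end{equation}
and $|a|^2/D$ is an integer. We shall count the possible values of $D$, and then those of $m$.

\medskip

\noindent{\it Step 1. The denominators of the angles.} Identify the plane $a^\perp$ isometrically with $\C$. For $w,w'\in W_a$ with $w'\neq\pm w$, write
$$w'/w=e^{i\vartheta},\qquad2\cos\vartheta=\frac{2\,w\cdot w'}{m}=\frac sq,$$
where the last fraction is in lowest terms and $q>0$. Note that $q$ divides $m$. We claim that
\begin{equation}\label{Dt}
4q^2\sin^2\vartheta=(2q-s)(2q+s)=Dt\qquad\text{for some positive integer }t.
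\end{equation}
As in \cite[Section 3.1]{BM}, consider the cross product. The vector $d_\Lambda^{-1/2}\,w\times w'$ lies in $\Lambda^*$, so $d_\Lambda^{1/2}\,w\times w'$ lies in $\Lambda$. Being parallel to $a$, it is an integer multiple of $a/\ct(a)$. Thus $d_\Lambda m^2\sin^2\vartheta$ is an integer multiple of $A_0$, and so is $d_\Lambda m^2(4q^2-s^2)$. By \eqref{defD}, this proves \eqref{Dt}.

The quotients $w'/w$ are algebraic numbers. Extend each $v_p$ to the algebraic numbers in $\C$, fix $w_0\in W_a$, and put $\nu_p(w)=v_p(w/w_0)$. Since $s/q=w'/w+w/w'$, we have
\begin{equation}\label{line}
v_p(q)=|\nu_p(w)-\nu_p(w')|.
\end{equation}

\medskip

\noindent{\it Step 2. Selecting $k$ points.} Given pairwise nonparallel $w_1,\ldots,w_r\in W_a$, let $\vartheta_{ij},q_{ij},s_{ij},t_{ij}$ be the quantities attached to the pair $(w_i,w_j)$. Let $R$ be the least common multiple of the $q_{ij}$, which is a divisor of $m$. By \eqref{line}, the numbers $\nu_p(w_i)$ lie in an interval of length $v_p(R)$. A point of this interval separates at most $r^2/4$ pairs of them, so $\sum_{i<j}v_p(q_{ij})\leq\frac14r^2v_p(R)$. This is the inequality of Cilleruelo and C\'ordoba \cite{CC}, and it implies
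\begin{equation}\label{CCineq}
\min_{i<j}q_{ij}^2\leq R^{\,r/(r-1)}.
\end{equation}
In particular, among any $k^2+1$ pairwise nonparallel points of $W_a$ there is a pair with $q^2\leq Y^{1+\eps}$. The set $W_a$ contains more than $M/2$ pairwise nonparallel points. By Ramsey's theorem we can therefore choose pairwise nonparallel $w_1,\ldots,w_k\in W_a$ with $q_{ij}^2\leq Y^{1+\eps}$ for all $i<j$. From \eqref{sizes} and \eqref{Dt} we get
\begin{equation}\label{qt}
\tfrac18Y^{1-\eps}\leq q_{ij}^2\leq Y^{1+\eps}\qquad\text{and}\qquad1\leq t_{ij}\leq8Y^{2\eps}.
\end{equation}

\medskip

\noindent{\it Step 3. The number of values of $D$.} For $i=1,2,3$, let $u_i$ be the positive integer such that, for each $p$, the valuation $v_p(u_i)$ is the distance from $\nu_p(w_i)$ to the median of $\nu_p(w_1),\nu_p(w_2),\nu_p(w_3)$. By \eqref{line} this is well defined, and
$$q_{12}=u_1u_2,\qquad q_{13}=u_1u_3,\qquad q_{23}=u_2u_3.$$
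Hence $u_1u_2u_3\leq Y^{3(1+\eps)/4}$, which leaves $O(Y^{3/4+\eps})$ choices for $(u_1,u_2,u_3)$. There are $O(Y^{6\eps})$ choices for $(t_{12},t_{13},t_{23})$.

These six integers determine $D$. In fact, by \eqref{Dt}, the three numbers
$$|\sin\vartheta_{ij}|=\frac{\sqrt{D\,t_{ij}}}{2u_iu_j}\qquad(1\leq i<j\leq3)$$
are the sines of the angles of a triangle with sides parallel to $w_1,w_2,w_3$. Their ratios do not involve $D$. By the law of sines, these ratios determine the triangle up to similarity. They therefore determine the sines themselves, and hence $D$. We conclude that $D$ takes $O(Y^{3/4+7\eps})$ values.

\medskip

\noindent{\it Step 4. The number of values of $n$.} Fix $D$. By \eqref{Dt}, \eqref{qt} and the divisor bound, there are $O(Y^{3\eps})$ choices for each pair $(q_{1j},s_{1j})$, and such a pair determines $w_j/w_1$ up to complex conjugation. So there are $O(Y^{3(k-1)\eps})$ choices for $(w_2/w_1,\ldots,w_k/w_1)$. This tuple determines all the $q_{ij}$ and their least common multiple $R$. By \eqref{CCineq} with $r=k$ and \eqref{qt},
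$$R\geq\big(\tfrac18Y^{1-\eps}\big)^{1-1/k}\geq\tfrac18Y^{1-\eps-1/k}.$$
The integer $m/R$ thus takes $O(Y^{\eps+1/k})$ values. By \eqref{sizes}, the integer $|a|^2/D$ takes $O(Y^\eps)$ values. Since $4n=|a|^2+m$, the number of exceptional $n$ is $O(Y^\alpha)$, where
$$\alpha=\frac34+7\eps+3(k-1)\eps+2\eps+\frac1k=\frac34+\frac4k+\frac6{k^2}\leq\frac34+\frac6k.$$
Theorem \ref{Thm4} is proved. \qed


\section{Proof of Theorem \ref{Thm1} - part (a): congruences modulo small primes}

\subsection{Reduction to the form $Q$}
Let $u\neq0$ be given by \eqref{eigenfunction}. The even function $f_0(x)=\max\{|g(x)|,|g(-x)|\}$ satisfies $\|f_0\|_{\ell^2}^2\leq2\|u\|_{L^2}^2$. Let $Q$ be the form associated with $f=f_0/\|f_0\|_{\ell^2}$ in Section \ref{prelim}. Expanding $|u|^4$ and integrating, we find that
$$\|u\|_{L^4}^4\leq\|f_0\|_{\ell^2}^4\sum_{x_1+x_2+x_3+x_4=0}f(x_1)f(x_2)f(x_3)f(x_4).$$
A quadruple in this sum that is not in $\Sigma$ has $x_1+x_j=0$ for some $j\in\{2,3,4\}$, and each of these three cases contributes $1$. Hence
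\begin{equation}\label{reduction}
\|u\|_{L^4}^4\leq4\big(3+Q[1]\big)\,\|u\|_{L^2}^4.
\end{equation}
Our task is to bound $Q[1]$, and Theorem \ref{Thm2} tells us that
\begin{equation}\label{main}
Q[\Omega(a)]\leq9\,Q[1]+12\log(4n).
\end{equation}

\subsection{The logarithmic bound}
We show that $\Omega$ is at least $10$ on average, up to an admissible error, by the argument of Gallagher's larger sieve \cite{G}. Put $y=2\log(4n)$ and $T=e^{16}$. For $a\in\A_n$, let $\mathcal P_a$ be the set of primes $p\in(y,Ty]$ that do not divide $2n|a|^2m$. This last integer is at most $(4n)^3$, so its prime factors larger than $y$ satisfy $\sum p^{-1}\log p\leq3/2$. The estimates of Mertens and Chebyshev,
$$\Big|\sum_{p\leq z}\frac{\log p}{p}-\log z\Big|\leq2\qquad\text{and}\qquad\sum_{p\leq z}\log p\leq2z\qquad(z\geq2),$$
then give
\begin{equation}\label{mertens}
\sum_{p\in\mathcal P_a}\frac{\log p}{p}\geq10\qquad\text{and}\qquad\sum_{p\in\mathcal P_a}\log p\leq2Ty.
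\end{equation}

Let $p\in\mathcal P_a$. Since $p\nmid|a|^2$, the equation $w\cdot a=0$ defines a plane in $\Lambda/p\Lambda$. Since $p\nmid m$, the function $|w|^2-m$ is a nonzero polynomial of degree at most two on that plane, and it has at most $2p$ zeros there. So $W_a$ meets at most $2p$ classes modulo $p\Lambda$, and the Cauchy-Schwarz inequality yields
$$\sum_{\substack{w,w'\in W_a,\ w'\neq\pm w\\ w-w'\in p\Lambda}}F_a(w)F_a(w')\geq\frac{\|F_a\|_{\ell^1}^2}{2p}-2\|F_a\|_{\ell^2}^2.$$
For a pair in this sum, the lattice vector $c=(w-w')/2$ lies in $p\Lambda$, because $p$ is odd. As $p\nmid 2n$, the prime $p$ contributes at least $2\log p$ to $\Omega(c)$. Using the symmetry of $Q$, together with \eqref{Fa}, \eqref{mertens} and the bound $\sum_a\|F_a\|_{\ell^1}^2\geq Q[1]$, we obtain
$$Q[\Omega(a)]=Q[\Omega(c)]\geq\sum_{a\in\A_n}\sum_{p\in\mathcal P_a}\Big(\frac{\log p}{p}\,\|F_a\|_{\ell^1}^2-4(\log p)\,\|F_a\|_{\ell^2}^2\Big)\geq10\,Q[1]-8Ty.$$
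Now \eqref{main} gives $Q[1]\leq(8T+6)\,y$, and part (a) follows from \eqref{reduction}. \qed

\subsection{Proof of Corollary \ref{Cor3}}
If $\theta>e^{-27}$, the claim is contained in part (a). Let $\theta\leq e^{-27}$. The function $f$ is supported in the union of the cap and its antipodal image. Four points of this union that add up to zero cannot all lie in the same cap, so two of them satisfy $|x_i+x_j|\leq2\theta\sqrt n$. Hence $\min\{A,B,C\}\leq4n\theta^2$ and $\Omega(a)+\Omega(b)+\Omega(c)\geq2\log(1/\theta)$. By symmetry,
$$Q[\Omega(a)]\geq\tfrac23\log(1/\theta)\,Q[1]\geq\big(9+\tfrac13\log(1/\theta)\big)\,Q[1].$$
From \eqref{main} we get $Q[1]\leq36\log(4n)/\log(1/\theta)$, and \eqref{reduction} finishes the proof. \qed

\subsection{The other flat tori}\label{irrational}
Suppose that the lattice $\Lambda$ is not homothetic to an integral lattice. Let $u=\sum_{x\in\E}g(x)e^{ix\cdot\xi}$, where $\E=\{x\in\Lambda;\ |x|=\lambda\}$ and $\lambda>0$. In a basis of $\Lambda$, the conditions $P(x)=1$, for $x\in\E$, form a linear system with rational coefficients for an unknown quadratic form $P$. The solution $|x|^2/\lambda^2$ is not rational, so it is not the only one. Thus some nonzero quadratic form $P_0$ vanishes on $\E$.

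If $a\neq0$ has five or more representations $a=x_1+x_2$ with $x_1,x_2\in\E$, then $P_0$ vanishes at five points of the circle $|x|=|a-x|=\lambda$, and hence on all of it. The plane of this circle misses the origin, so the zero set of $P_0$ is the cone over the circle. This determines $a$ up to sign. For these two vectors and for $a=0$ we use $|g*g(a)|\leq\|g\|_{\ell^2}^2$. For all other $a$ we use $|g*g(a)|^2\leq4\,(|g|^2*|g|^2)(a)$. Summing over $a$ gives $\|u\|_{L^4}^4\leq7\|u\|_{L^2}^4$.


\section{Proof of Theorem \ref{Thm1} - parts (b) and (c): removing the logarithm}

\subsection{The weight and thin vectors}
Let $n^\sharp$ be the quotient of $4n$ by the product of the simple primes. If $\mathrm{sq}(n)=\prod_{p^2\mid n}p^{v_p(n)}$ is the squarefull part of $n$, then
\begin{equation}\label{sharp}
n^\sharp\leq8\,d_\Lambda\,\mathrm{sq}(n).
\end{equation}
The following lemma shows that, when $n^\sharp$ is small, the weight is large at every vector that is not thin.

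\begin{lemma}\label{Lem8}
For every $a\in\A_n$ we have
$$\log\frac{4n}{D(a)}\leq\Omega(a)+\log\big(d_\Lambda\,(n^\sharp)^4\big).$$
\end{lemma}

\begin{proof}
Write $A=|a|^2$. If $p$ is simple, we use the trivial bound $v_p(A/D(a))\leq v_p(A)$. Let $p$ be any other prime. Since $A+m=4n$, we have $\min\{v_p(A),v_p(m)\}\leq v_p(4n)$. Then \eqref{defD} gives
\begin{align*}
v_p\big(A/D(a)\big)&\leq2v_p(\ct(a))+v_p(d_\Lambda)+2v_p(4n)\\
&\leq2\big(v_p(\ct(a))-v_p(4n)\big)_++v_p(d_\Lambda)+4v_p(4n).
\end{align*}
Multiply by $\log p$, sum over all primes, and add $\log(4n/A)$ to both sides.
\end{proof}

\subsection{The uniform bound}
Fix $k\geq3$, and let $\eps=k^{-2}$ and $M$ be as in Theorem \ref{Thm4}. Suppose that $n$ satisfies the following conditions:
\begin{itemize}
\item[(i)] $\eps\log(4n)\geq36$ and $d_\Lambda(n^\sharp)^4\leq(4n)^{\eps/2}$;
\item[(ii)] $\#W_a\leq M$ for every $\eps$-thin $a\in\A_n$.
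\end{itemize}
By (ii), the Cauchy-Schwarz inequality and \eqref{Fa}, the quadruples for which $a$ is $\eps$-thin contribute at most $M$ to $Q[1]$. For the others, Lemma \ref{Lem8} and (i) give $\Omega(a)\geq\frac\eps2\log(4n)$. Hence, by \eqref{main} and (i),
$$\frac\eps2\log(4n)\,\big(Q[1]-M\big)\leq Q[\Omega(a)]\leq\frac\eps4\log(4n)\,Q[1]+12\log(4n).$$
It follows that $Q[1]\leq2M+48/\eps$, and \eqref{reduction} yields
\begin{equation}\label{uniform}
K(\Lambda,n)\leq4\big(3+2M(k)+48k^2\big).
\end{equation}
The right-hand side depends only on $k$.

\subsection{The exceptional set}
By Theorem \ref{Thm4}, condition (ii) fails for $O_k(X^{3/4+6/k})$ integers $n\leq X$. By \eqref{sharp}, condition (i) fails for only finitely many squarefree $n$. Choosing $k\geq\max\{3,6/\eta\}$ proves part (c).

For part (b) take $k=25$, so that (ii) fails for $O(X^{0.99})$ integers $n\leq X$. If $n\in(X/2,X]$ is large and violates (i), then by \eqref{sharp} it has a squarefull divisor of size $\gtrsim_\Lambda X^{\eps/8}$. There are $O(z^{1/2})$ squarefull integers up to $z$, so the reciprocals of those exceeding $z$ add up to $O(z^{-1/2})$. The number of such $n$ is therefore $O_\Lambda(X^{1-\eps/16})$, and $\eps/16=10^{-4}$. Summing over dyadic intervals proves part (b), and with it Theorem \ref{Thm1}. \qed

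\medskip

\noindent{\sc Remark:} For large squarefree $n$, condition (ii) is the only obstacle to \eqref{uniform}. By \eqref{qt}, a thin circle with many points comes close to equality in \eqref{CCineq}. The same near equality occurs for the lattice points on an arc of length $r^{1/2}$ of a planar circle of radius $r$, whose number is conjectured to be bounded (see \cite{CG}). We do not know how to rule it out for an individual circle.


\end{document}
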